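\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Var}{\operatorname{Var}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\title{Subspace pinning, Reed-Muller codes and the gap to capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}

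\begin{document}

\begin{abstract}
Reed-Muller (RM) codes achieve Shannon capacity on symmetric channels, but the known proofs need the rate to stay below capacity by an inverse power of $\log N$, where $N$ is the blocklength. For the closely related polar codes, an inverse power of $N$ suffices. We prove that it suffices for RM codes as well, on every binary memoryless symmetric channel. We determine all the layer entropies studied by Abbe, Sandon, Shashkov and Viazovska up to $N^{1-\gamma}$, and at constant rates we find the exact exponent of the bit and block error probabilities. On the erasure channel we obtain the optimal gap, of order $N^{-1/2}$. The proofs rest on a \emph{subspace pinning lemma}: after $N^{1-\gamma}$ of its values are revealed, any random function on $\F_2^m$ is close to having independent values on a random affine subspace of dimension $0.99m$.
\end{abstract}

\maketitle
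\tableofcontents

\section{Coding problem}

Shannon's theorem identifies the rates at which reliable communication is possible as the blocklength $N$ grows. Two finer questions are how close to capacity a code of length $N$ can operate, and how small its error probability then is. Random linear codes come within order $N^{-1/2}$ of capacity, which is the best possible \cite{PPV}. Polar codes come within $N^{-\gamma}$ for some $\gamma>0$ \cite{GX,HAU}. This paper studies both questions for Reed-Muller codes.

A binary memoryless symmetric (BMS) channel $\sW$ is a mixture of binary symmetric channels (BSCs) whose crossover probability is shown to the receiver. We write $\sC$ for its capacity and $\sB=\int\sqrt{\sW(y|0)\sW(y|1)}$ for its Bhattacharyya parameter. For BSC$(\delta)$ these are $1-h(\delta)$ and $2\sqrt{\delta(1-\delta)}$, where $h$ is the binary entropy function. Logarithms are in base $2$.

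Let $X$ be a uniform codeword of a linear code and $Y$ the channel output.
\begin{itemize}
\item The \emph{bit-error probability} $P_{\rm bit}$ is the maximum over coordinates $x$ of the error probability of the best estimator of $X_x$ from $Y$.
\item The \emph{block-error probability} $P_{\rm block}$ is the error probability of the best estimator of $X$ from $Y$.
\end{itemize}

\begin{definition}
A family of codes has a polynomial gap to capacity on $\sW$ if, for some $\gamma>0$, $P_{\rm block}\to0$ along every sequence of its codes with length $N\to\infty$ and rate at most $\sC-N^{-\gamma}$.
\end{definition}

\section{Reed-Muller codes}

The code $\Cc=RM(m,r)$ consists of the functions $\F_2^m\to\F_2$ of degree at most $r$. It is $\{0\}$ for $r<0$ and contains all functions for $r\ge m$. Its length, dimension, rate, redundancy and minimum distance are
\[
N=2^m,\qquad K=\binom m{\le r},\qquad R=K/N,\qquad \rho=1-R,\qquad d=2^{m-r}.
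\]
The code is invariant under affine bijections of $\F_2^m$, and its dual is $\Cc^\perp=RM(m,m-r-1)$. We identify a binary vector $f$ with its support, and write $|f|$ for its weight and $f_B$ for its restriction to a set $B$.

Following \cite{ASSV}, send a uniformly random polynomial through $\sW$ and split its coefficient vector $U$ by degree. The \emph{layer entropies} are
\[
a_{m,r}=H(U_{\le r}\mid Y,U_{>r}),\qquad a_{m,r}-a_{m,r-1}=H(U_r\mid Y,U_{>r}).
\]
By the symmetry of the channel, $a_{m,r}$ is also $H(X\mid Y)$ when $X$ is uniform in $RM(m,r)$. In particular $a_{m,r}\ge (K-N\sC)_+$.

\section{Main result}

Theorem 3.1 of \cite{ASSV} shows that on the BSC, if $R\le(1-\eps)\sC$ for a fixed $\eps>0$, then $a_{m,r}\le N2^{-\Omega(\sqrt m)}$ and $P_{\rm bit}\le 2^{-\Omega(\sqrt m)}$. We improve both bounds and the range of rates.

\begin{theorem}\label{main}
There is an absolute constant $\gamma>0$ for which the following holds. Let $\sW$ be a BMS channel with $0<\sC<1$, and let $m$ be sufficiently large.
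\begin{enumerate}
\item {\bf (Layer entropies)} For every $0\le r\le m$,
\[
0\le a_{m,r}-(K-N\sC)_+\le N^{1-\gamma}.
\]
\item {\bf (Polynomial gap and error exponent)} If $R\le \sC-N^{-\gamma}$, then
\[
P_{\rm block}\le 2^{o(d)}\,\sB^{d}+2^{-N^{2/3}}.
\]
If moreover $R$ is bounded away from $0$, then $P_{\rm bit}$ and $P_{\rm block}$ are both equal to $\sB^{(1+o(1))d}$.
\item {\bf (Optimal gap for erasures)} Let $R$ be bounded away from $0$ and $1$, and fix an integer $j\ge0$. The probability that the values at $K+j$ distinct random points determine the codewords of $RM(m,r)$ tends to $\prod_{i>j}(1-2^{-i})$.
\end{enumerate}
\end{theorem}

By (1), every layer but one has entropy within $N^{1-\gamma}$ of $0$ or of its maximum $\binom mr$. In (2), $d=N^{1/2+o(1)}$ at constant rates. The limit in (3) is the same as for a uniformly random generator matrix. It implies that on the erasure channel
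\[
P_{\rm block}=\pp[\mathrm{Bin}(N,\sC)<K]+o(1),
\]
and no code does better by more than $o(1)$. For the BSC we do not reach the optimal gap: our $\gamma$ is small, and Section~\ref{sec:open} states what remains open. All results concern optimal decoding, with no claim of efficiency.

Part (3) also gives the part of the Wang--Williams conjecture that is left open in \cite{An}.

\begin{corollary}\label{ww}
As $m\to\infty$ through odd values, the fraction of functions $\{0,1\}^m\to\{\pm1\}$ that are the sign of a real polynomial of degree at most $(m-1)/2$ tends to $1/2$.
\end{corollary}

The proof of Theorem~\ref{main} bounds the entropy of an \emph{arbitrary} distribution on codewords in terms of its marginals. The bound forces any codeword that competes with the transmitted one to lie at the same distance as it would in a random code. For erasures, this statement for $\Cc$ and $\Cc^\perp$ gives (3). For the BSC, the role of the dual code is played by the Fourier spectrum of the square root of the output density.

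\subsection{Combinatorial result: the subspace pinning lemma}

The classical pinning lemma \cite{Mo,RT} says that revealing a few coordinates of a random vector makes a small random set of coordinates nearly independent. We need this for a large and structured set.

\begin{lemma}[Subspace pinning]\label{pin}
There is $c_0>0$ such that the following holds for all large $m$ and all integers $20\le L\le m^{1/10}$. Put $\beta=N^{-c_0/L^5}$. There is $n\in[m-3m/L,m]$ such that for every random function $f:\F_2^m\to\F_2$, some set $B\subseteq\F_2^m$ with $|B|\le\beta N$ satisfies
\[
\E_V\Big[\sum_{x\in V}H(f_x\mid f_B)-H(f_V\mid f_B)\Big]\le\beta\,2^n,
\]
where $V$ is a uniformly random affine subspace of dimension $n$.
\end{lemma}

\section{Related literature}

We group the earlier work by method, and indicate what we take from it.
\begin{itemize}
\item \emph{Weight enumerator.} The bounds of \cite{KLP,ASW,SS} give capacity results for rates tending to $0$ or $1$; see also \cite{BHSS}. Lemma~\ref{light} is a simple bound of this type. Samorodnitsky \cite{Sa} bounded the weight enumerator by the performance under erasures, and \cite{HSS} deduced that constant-rate RM codes correct a constant fraction of random errors. Lemma~\ref{iid}(c) is their argument at high rate.

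\item \emph{Sharp thresholds.} Kudekar et al.\ \cite{K17} proved that RM codes achieve capacity on the erasure channel, and Anthony \cite{An} recently carried this out at a gap of order $m^{-1/2}$. Hassani et al.\ \cite{HKOPU} showed that the transition of $P_{\rm block}$ has width $N^{-1/2+o(1)}$, but their result does not locate it.

\item \emph{Nesting and boosting.} Reeves and Pfister \cite{RP} proved that $P_{\rm bit}\to0$ below capacity on BMS channels. Abbe and Sandon \cite{AS} proved $P_{\rm block}\le2^{-2^{\Omega(\sqrt m)}}$ at a constant gap; see \cite{AS2,PR} for simplifications. On the BSC, the inequality of Tillich and Z\'emor \cite{TZ} upgrades this to $2^{-\Omega(d)}$, with a constant that depends on the gap. These proofs compare RM codes with different parameters, whose rates differ by at least order $m^{-1/2}$.

\item \emph{Polarization.} Abbe and Ye \cite{AY} showed that the bit entropies of RM codes polarize, and \cite{ASSV} proved layer polarization from the polynomial Freiman-Ruzsa theorem. We use the weak capacity theorem of \cite{RP,ASSV} as an input. Section~\ref{sec:block} adapts the list decoders of \cite{ASSV} and \cite{K16,AS}.
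\end{itemize}
To our knowledge, no gap smaller than an inverse power of $m$ was known at constant rate, even for erasures.

Three further ideas come from elsewhere. The construction behind Lemma~\ref{pin} was suggested by the Nisan--Wigderson reconstruction argument, as used in \cite{CIKK}. The square root of the output density appears in the duality between the BSC and the pure-state channel \cite{Re}. The reduction from BMS channels to the BSC is due to \c{S}a\c{s}o\u{g}lu \cite{Sas}.

\section{Set-up for the proof of Theorem \ref{main}}

\subsection{Conventions and quoted results}

Fix $\kappa\in(0,1/2)$. Unless stated otherwise we assume $\kappa\le R\le1-\kappa$, so that $r=m/2+O(\sqrt m)$, and we take $m$ large. The positive constants $c,C$ and the symbols $O,o$ may depend on $\kappa$ and on a parameter $\eps$. The exponents $\gamma_i>0$ are absolute.

We freely use $h(t)\le2\sqrt t$, Pinsker's inequality $D(\mu\|\nu)\ge2\|\mu-\nu\|_{TV}^2$, and the bounded differences inequality. We write $W_1$ for the minimum over couplings of the expected Hamming distance. We also use the following results.
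\begin{itemize}
\item[(T1)] (Submodularity \cite{KV}.) For independent random vectors $\xi,(\xi_x)$ over $\F_2$, the function $F\mapsto H(\xi+\sum_{x\in F}\xi_x)$ is increasing and submodular.
\item[(T2)] (Shearer.) If $\Lambda$ is submodular and a random $F\subseteq\Omega$ contains each point with probability $t$, then $\E\Lambda(F)\ge(1-t)\Lambda(\emptyset)+t\Lambda(\Omega)$.
\item[(T3)] (Marton \cite{Ma}.) If $\nu$ is a product measure on $\F_2^M$, then $W_1(\mu,\nu)\le\sqrt{M\,D(\mu\|\nu)}$ for every $\mu$.
\item[(T4)] (Sharp thresholds \cite{Ta,FK}.) Let $e(p)$ be the $p$-biased probability of an increasing event in $\{0,1\}^M$ that is invariant under a transitive group. For $p\le1/2$ and an absolute $c>0$, $e'(p)\ge \frac{c\ln M}{p\ln(2/p)}\,e(p)(1-e(p))$.
\item[(T5)] (Mrs.\ Gerber's lemma \cite{WZ}.) For each $p$, $h(p+\delta-2p\delta)$ is a convex function of $h(\delta)$.
\item[(T6)] (Weak capacity \cite{RP,ASSV}.) On a fixed BSC, RM codes with $\limsup R<\sC$ have $P_{\rm bit}\to0$, and hence $H(X\mid Y)=o(N)$.
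\end{itemize}

\subsection{Independent noise}

Let $\Dc=RM(n,j)$ have redundancy $\rho'\in[0,1]$ and syndrome map $s$, with $n$ large. For $\alpha:\F_2^n\to[0,1]$, let $Z$ have independent coordinates $Z_x\sim\mathrm{Ber}(\alpha_x)$, and put
\[
\Sigma(\alpha)=H(s(Z)),\qquad \Hc(\alpha)=H(Z\mid s(Z))=\sum_xh(\alpha_x)-\Sigma(\alpha).
\]
Note that $\Hc(\alpha)=H(X\mid X+Z)$ for $X$ uniform in $\Dc$. Both $\Sigma$ and $\Hc$ are unchanged by $\alpha_x\mapsto1-\alpha_x$. Both increase with $\alpha_x\in[0,1/2]$, since raising $\alpha_x$ amounts to adding independent noise. Let $\psi(t)=2^{-n}\Hc(\alpha)$ for the constant function $\alpha=t$.

\begin{lemma}\label{iid}
The following hold uniformly in $j$ and $t$.
\begin{enumerate}
\item[(a)] $\psi(t)\le(h(t)-\rho')_++o(1)$.
\item[(b)] If $h(t)\ge\rho'+\eps$, then $\psi(t)\le h(t)-\rho'+2^{-c\sqrt n}$.
\item[(c)] For an absolute constant $A_0$, if $t\le(\rho'/4)^{A_0}$, then $\psi(t)\le2^{1-n}$.
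\end{enumerate}
\end{lemma}

\begin{proof}
(a) Fix $\eps>0$ and let $t_i\le1/2$ satisfy $h(t_i)=i\eps$. Take the largest $i$ with $\rho'\ge(i+1)\eps$, or $i=0$ if there is none. By (T6), $\psi(t_i)=o(1)$. This is uniform, because $\psi$ increases with $j$ and there are finitely many $i$. As $\psi$ and $h-\psi$ increase on $[0,1/2]$,
\[
\psi(t)\le\psi(t_i)+(h(t)-h(t_i))_+\le(h(t)-\rho')_++2\eps+o(1).
\]

(b) This is essentially the converse bound of \cite{AS}, and we follow \cite{AS2}. Let $Y=X+Z$, let $M$ be the conditional mean of $(-1)^{X_0}$ given $(Y_x)_{x\ne0}$, and let $q=\E M^2$. By the chain rule and transitivity,
\[
\psi(t)-h(t)+\rho'=1-2^{-n}H(Y)\le I(Y_0;(Y_x)_{x\neq0})\le q.
\]
Put $k=\lfloor\eps\sqrt n/2\rfloor$. The code $RM(n+k,j)$ has redundancy at most $\rho'+\eps/2$. For this code $H(X_0\mid Y)\ge2^{-n-k}H(X\mid Y)\ge\eps/2$, so every estimator of $X_0$ errs with probability at least $\eps^2/16$.

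Now compute $M$ on each $n$-dimensional linear subspace $V\subseteq\F_2^{n+k}$, and estimate $(-1)^{X_0}$ by the sign of the average. The variable $G_V=(-1)^{X_0}M_V$ depends only on the noise on $V\setminus\{0\}$, and $\E G_V=\E G_V^2=q$. In the biased Fourier basis, Cauchy--Schwarz gives
\[
\Var(\E_VG_V)\le\sum_{\emptyset\ne I\not\ni0}\pp_V[I\subseteq V]\,\E_V\widehat{G_V}(I)^2\le2^{-k}q.
\]
So the estimator errs with probability at most $2^{-k}/q$, and $q\le16\eps^{-2}2^{-k}$.

(c) We may assume $\rho'>0$, so $\rho'\ge2^{-n}$. Let $\nu(E)$ be the dimension of the subcode of $\Dc$ supported in $E$, and let $E_p$ contain each point independently with probability $p$. Let $e(p)$ be the probability that some $f\in\Dc$ with $f_0=1$ is supported in $E_p\cup\{0\}$. Then $\E\nu(E_p)=2^n\int_0^pe$. Thus $\int_0^1(1-e)=\rho'$, which gives $1-e(\rho'/2)\ge\rho'/2\ge2^{-n-1}$.

The event defining $e$ is $GL_n(\F_2)$-invariant. Integrating (T4) from $p=2(\rho'/4)^A$ to $\rho'/2$ gives $e(p)\le2^{n+1}A^{-cn}\le2^{-n}$, for a large absolute $A$. Hence $\E\nu(E_p)\le1$. For $y=2^p-1\ge p/2$,
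\[
\sum_{f\in\Dc}y^{|f|}=\E\,2^{\nu(E_y)}\le2^{\E\nu(E_p)}\le2.
\]
The middle inequality holds for any set function with increments in $[0,1]$. It follows one coordinate at a time from $\log(1-y+y2^v)\le pv$ for $v\in[0,1]$, which holds by convexity.

Finally, let $\mathcal L_f$ be the likelihood ratio of $X+f$ to $X$. If $2\sqrt t\le y$, then
\[
H(X\mid Y)=\E\log\sum_f\mathcal L_f\le2\log\sum_f\E\sqrt{\mathcal L_f}\le2\log\sum_fy^{|f|}\le2.
\]
So we can take $A_0=2A+1$.
\end{proof}

The next lemma treats unequal noise levels. Its second part gives a small gain when the noise is confined to part of the space.

\begin{lemma}\label{noniid}
\begin{enumerate}
\item[(a)] $\Hc(\alpha)\le\sum_x\psi(\alpha_x)$.
\item[(b)] If $\rho'\ge\eps$ and $h(\alpha_x)\ge\rho'+\eps$ for all $x$ in a set $\Omega$, then
\[
\Sigma(\alpha)\ge(\rho'-2^{-c\sqrt n})|\Omega|+cn^{-1/2}|\Omega|(1-2^{-n}|\Omega|).
\]
\end{enumerate}
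\end{lemma}

\begin{proof}
We may assume $\alpha\le1/2$.

(a) List $0$ and the values of $\alpha$ as $0=t_0<t_1<\cdots$, and put $\Omega_i=\{\alpha\ge t_i\}$. Let $\Lambda_i(F)$ be the increase in $\Sigma$ when the constant function $t_{i-1}$ is raised to $t_i$ on $F$. By (T1), and by (T2) for a random translate of $\Omega_i$,
\[
\Sigma(\min(\alpha,t_i))-\Sigma(\min(\alpha,t_{i-1}))\ge\Lambda_i(\Omega_i)\ge2^{-n}|\Omega_i|\,\Lambda_i(\F_2^n).
\]
Summing over $i$ gives $\Sigma(\alpha)\ge\sum_x(h-\psi)(\alpha_x)$.

(b) We may assume $\Omega\ne\emptyset$, so $\rho'\le1-\eps$. Write $\Dc^\perp=RM(n,j')$, and let $\rk(\Omega)$ be the dimension of its restriction to $\Omega$. We first prove the following weak form of Wei's theorem \cite{We}:
\begin{equation}\label{wei}
\rk(\Omega)\ge\rho'|\Omega|+cn^{-1/2}|\Omega|(1-2^{-n}|\Omega|).
\end{equation}
Take $v\ne0$ as the last basis vector, and let $\Omega_0,\Omega_1\subseteq\F_2^{n-1}$ be the two slices of $\Omega$. By the Plotkin decomposition, $\rk(\Omega)$ is at least the rank of $RM(n-1,j')$ on $\Omega_0\cup\Omega_1$ plus the rank of $RM(n-1,j'-1)$ on $\Omega_0\cap\Omega_1$. These codes have rates $\rho'\pm g$, where $g=2^{-n}\binom{n-1}{j'}\ge cn^{-1/2}$. Applying (T2) to random translates gives $\rk(\Omega)\ge\rho'|\Omega|+g|\Omega_0\triangle\Omega_1|$. Since $|\Omega_0\triangle\Omega_1|=|\{x\in\Omega:x+v\notin\Omega\}|$, averaging over $v$ proves \eqref{wei}.

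Let $t_0<t_1\le1/2$ have entropies $\rho'+\eps/2$ and $\rho'+\eps$. Noise of level $t_1$ is obtained from noise of level $t_0$ by adding uniform bits on a random set $F$ of some density $p\ge c$. Conditioning on $F$ and using (T1) and (T2),
\[
\Sigma(\alpha)\ge\Sigma(t_1\mathbf 1_\Omega)\ge(1-p)\Sigma(t_0\mathbf 1_\Omega)+p\rk(\Omega).
\]
By (a) and Lemma~\ref{iid}(b), $\Sigma(t_0\mathbf 1_\Omega)\ge(\rho'-2^{-c\sqrt n})|\Omega|$. Now use \eqref{wei}.
\end{proof}

\subsection{Light codewords}

Put $k_0=N2^{-m^{2/3}}$. The following proof is the derivative method of \cite{KLP}.

\begin{lemma}\label{light}
If $R\le1-\kappa$, then $\Cc$ has at most $2^{o(k)}$ words of weight $k$, uniformly for $d\le k\le k_0$.
\end{lemma}

\begin{proof}
Choose $\ell$ with $4k\le2^{m-\ell}<8k$, so that $\ell\ge m^{2/3}-3$. For a linear surjection $\pi:\F_2^m\to\F_2^{m-\ell}$, the function $f^\pi(y)=\sum_{\pi x=y}f_x$ lies in $RM(m-\ell,r-\ell)$. By Hoeffding's inequality this code has dimension at most $8ke^{-c\ell^2/m}$.

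If $|f|=k$, then for each $x$ and a random $\pi$ we have $f^\pi(\pi x)=f_x$ with probability at least $3/4$. Hence $f$ is the pointwise majority of some $8m$ functions $f^\pi\circ\pi$. It is therefore described by $8m(m^2+8ke^{-cm^{1/3}})=o(k)$ bits, where we used $k\ge d\ge N^{1/3}$.
\end{proof}

\section{Proof of Theorem \ref{main}}

The first subsection proves the pinning lemma. The second combines it with the estimates for independent noise to bound the entropy of any random codeword. The third deduces the weight of competing codewords. The last three prove the three parts of the theorem.

\subsection{Proof of the subspace pinning lemma}

Put
\[
b=\lfloor m/(L+1)\rfloor,\qquad b'=\lfloor(1-1/L)b\rfloor,\qquad n=Lb',\qquad \sigma=(100L)^{-2}.
\]
Then $m-n\le3m/L$. Choose disjoint blocks $G_0,\dots,G_L\subseteq[m]$ of size $b$. Call $x\in\F_2^m$ \emph{balanced} if its weight on each block differs from $b/2$ by less than $\sigma b$, and let $A$ be the set of unbalanced points. Call $\xi=(\xi^1,\dots,\xi^L)\in(\F_2^{b'})^L$ balanced if each $|\xi^i|$ differs from $b'/2$ by less than $\sigma b$. In both spaces the fraction of unbalanced points is at most $\tau=2(L+1)e^{-2\sigma^2b}$.

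\medskip\noindent\textbf{Claim.} \emph{If $x$ and $\xi$ are balanced, there is an affine injection $\phi:\F_2^n\to\F_2^m$ with $\phi(\xi)=x$ that maps every lexicographic predecessor of $\xi$ into $A$.}
\medskip

We define $\phi(\xi+t)=x+Tt$ for a linear map $T$ acting on $t=(t^1,\dots,t^L)$ as follows.
\begin{itemize}
\item The bits of $t^i$ at the zeros of $\xi^i$ are copied to distinct zeros of $x$ in $G_i$.
\item The bits of $t^i$ at the ones of $\xi^i$ are encoded by a linear code of minimum distance greater than $2\sigma b$, and written on the ones of $x$ in $G_{i-1}$.
\end{itemize}
In each case the number of available positions exceeds the number of bits by at least $(\frac1{2L}-2\sigma)b\ge h(2\sigma)b$. So the codes exist by the Gilbert--Varshamov bound. The sets of positions are disjoint, so $T$ is injective.

Suppose that $\xi+t$ precedes $\xi$. Then the first nonzero bit of $t$ is at a one of $\xi$, say in block $i$. All earlier blocks of $t$ vanish. Hence on $G_{i-1}$ the vector $Tt$ is a nonzero codeword supported on the ones of $x$. The weight of $\phi(\xi+t)$ on $G_{i-1}$ is therefore less than $b/2-\sigma b$. This proves the claim.

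Let $g$ be a uniform affine bijection of $\F_2^m$ and let $B$ be any set. For balanced $x$ and $\xi$, the claim gives
\[
\E_gH(f_{gx}\mid f_{B\cup gA})\le\E_gH\big(f_{g\phi(\xi)}\mid f_B,\ (f_{g\phi(\xi')})_{\xi'<\xi}\big).
\]
Here $g\phi$ is a uniform affine injection, so the right side does not depend on $x$ or $\phi$. Averaging over $x$ and $\xi$ and using the chain rule,
\begin{equation}\label{onestep}
\E_g\E_xH(f_x\mid f_{B\cup gA})\le2^{-n}\E_VH(f_V\mid f_B)+2\tau.
\end{equation}

Now let $B_j=g_1A\cup\dots\cup g_jA$ for independent $g_i$. The numbers $\E\,\E_xH(f_x\mid f_{B_j})$ decrease in $[0,1]$. So for some $j\le\tau^{-1/2}$ the drop from $j$ to $j+1$ is at most $\sqrt\tau$. By \eqref{onestep}, some realization $B$ of $B_j$ satisfies
\[
\E_xH(f_x\mid f_B)-2^{-n}\E_VH(f_V\mid f_B)\le3\sqrt\tau,\qquad |B|\le\sqrt\tau N.
\]
Since $3\sqrt\tau\le N^{-c_0/L^5}$ for a small absolute $c_0$, Lemma~\ref{pin} follows. \qed

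\subsection{From pinning to an entropy bound for random codewords}

Let $L,n,\beta$ be as in Lemma~\ref{pin}. In uniformly random affine coordinates, write $\F_2^m$ as the union of the subspaces $V_z=\{z\}\times\F_2^n$, $z\in\F_2^{m-n}$. Let $s_z,\rho_z,\Hc_z,\psi_z$ refer to the code $RM(n,r-|z|)$, and put $\bar\psi=\E_z\psi_z$. Vandermonde's identity gives $\E_z\rho_z=\rho$.

\begin{proposition}\label{master}
For every random $f\in\Cc$ there is a set $B$ with $|B|\le\beta N$ such that the random marginals $\alpha_x=\pp[f_x=1\mid f_B]$ satisfy
\[
H(f)-3\beta^{1/4}N\le\E\sum_z\Hc_z(\alpha|_{V_z})\le\E\sum_x\bar\psi(\alpha_x).
\]
\end{proposition}

\begin{proof}
Take $B$ from Lemma~\ref{pin}. The sum of $f(z',\cdot)$ over all $z'\le z$ (coordinatewise) is the coefficient in $f$ of a monomial of degree $|z|$. It therefore lies in $RM(n,r-|z|)$. If the blocks are ordered by $|z|$, then $s_z(f_{V_z})$ is determined by the earlier blocks, and so
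\[
H(f)\le|B|+\sum_zH(f_{V_z}\mid s_z(f_{V_z}),f_B).
\]
Fix the coordinates, the index $z$ and the value of $f_B$. Let $2^nt$ be the divergence of the law of $f_{V_z}$ from the product of its marginals. By (T3), $f_{V_z}$ can be coupled with a sample $Z$ of that product so that $\E|f_{V_z}+Z|\le2^n\sqrt t$. Then
\[
H(f_{V_z}\mid s_z(f_{V_z}))\le H(Z)-H(s_z(Z))+H(f_{V_z}+Z)\le\Hc_z(\alpha|_{V_z})+2^{n+1}t^{1/4}.
\]
Each $V_z$ is a uniform affine subspace, so $\E t\le\beta$. Jensen's inequality gives the first bound. The second follows from Lemma~\ref{noniid}(a), because the block containing a given point has a uniform index $z$ independent of $\alpha$.
\end{proof}

We record the behaviour of $\bar\psi$ near $0$. Put $\zeta=(|z|-\frac{m-n}2)/\sqrt m$, which is sub-Gaussian. We have $\rho_z=\pp[\mathrm{Bin}(n,\frac12)>r-|z|]$ and $r-|z|-\frac n2=(O(1)-\zeta)\sqrt m\le\frac n8$. The standard lower bound for binomial tails gives $\rho_z\ge ce^{-C\zeta^2}$, and hence $\pp[\rho_z\le y]\le Cy^c$. By Lemma~\ref{iid}(c), $\bar\psi(t)\le Ct^ch(t)+2^{1-n}$. So for every $\eps>0$ there is $\eta>0$, independent of $m$ and $L$, with
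\begin{equation}\label{small}
\bar\psi(t)\le\eps t+2^{1-n}\qquad\text{for }t\le3\eta.
\end{equation}

We draw two consequences from Proposition~\ref{master}. The first is a strict entropy inequality.

\begin{proposition}\label{strict}
Let $0<\eps\le\kappa$, and suppose that $h\ge\rho+\eps$ on an interval $I=[w-\eps,w+\eps]\subseteq[0,1]$. Put
\[
\Phi(t)=(h(t)-\rho)_++\eps^2t\,\mathbf 1[t\notin I].
\]
Let $f\in\Cc$ be random with constant weight $k\ge k_0$, where $|k/N-w|\ge2\eps$. Then for some $B$ with $|B|\le N2^{-m^{0.9}}$, the marginals $\alpha_x=\pp[f_x=1\mid f_B]$ satisfy
\[
H(f)\le\E\sum_x\Phi(\alpha_x)-k/m^2.
\]
\end{proposition}

\begin{proof}
Apply Proposition~\ref{master} with $L=\lceil\log^2m\rceil$. Put
\[
\Omega=\{x:\alpha_x\in I\},\qquad M=\sum_{x\notin\Omega}\alpha_x,\qquad H_0=\E\sum_x\Phi(\alpha_x)+N2^{-m^{0.9}}.
\]
Changing one bit of $z$ changes $\rho_z$ by at most $n^{-1/2}$. So $|\rho_z-\rho|\le\eps/2$ for all but a fraction $2e^{-cL}\le m^{-10}$ of the indices $z$. Call these indices good.

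For $t\in I$, Lemma~\ref{iid}(b) for the good $z$ gives $\bar\psi(t)\le\Phi(t)+m^{-5}$. For $t\notin I$ we have $\bar\psi(t)\le\Phi(t)-\eps^2t/2+2^{1-n}$. This follows from \eqref{small}, with $\eps^2/2$ in place of $\eps$, when $t$ is small, and from Lemma~\ref{iid}(a) otherwise. Hence
\begin{equation}\label{b1}
H(f)\le H_0+\E\big[m^{-5}|\Omega|-\tfrac12\eps^2M\big].
\end{equation}
Alternatively, apply Lemma~\ref{noniid}(b) to $\Omega\cap V_z$ for good $z$, and use $h(t)\le2m(t+1/N)$ outside $\Omega$. Two distinct points of $V_z$ form a uniform pair of distinct points of $\F_2^m$, so averaging over the coordinates gives
\begin{equation}\label{b2}
H(f)\le H_0+\E\big[m^{-5}|\Omega|+2mM-cm^{-1/2}|\Omega|(1-|\Omega|/N)\big].
\end{equation}
Take the convex combination of \eqref{b1} and \eqref{b2} with weight $\eps^2/(16m)$ on the latter. It gives $H(f)\le H_0-\E G$, where
\[
G=\tfrac14\eps^2M+cm^{-3/2}|\Omega|(1-|\Omega|/N)-m^{-5}|\Omega|.
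\]
We always have $\sum_x\alpha_x=k$. Also $I$ is bounded away from $0$, so $|\Omega|\le Ck$. If $M\ge\eps k$, then $G\ge ck$. If $M<\eps k$, then $k<(w+2\eps)N$, so $k\le(w-2\eps)N$ by hypothesis. In this case
\[
k/2\le|\Omega|\le k/(w-\eps)\le(1-\eps)N,
\]
and $G\ge ckm^{-3/2}$. Since $N2^{-m^{0.9}}=o(k/m^2)$, the result follows.
\end{proof}

The second consequence is a container statement. Apart from few exceptions, every codeword is dense on one of a small family of sets.

\begin{proposition}\label{cont}
For every $\eps>0$ there are a constant $\eta>0$ and a family $\Tc\ni\emptyset$ of subsets of $\F_2^m$, with $\log|\Tc|\le N^{1-\gamma_1}$, such that the following holds. For all integers $k\ge0$ and $1\le\Delta\le N$, the number of $f\in\Cc$ of weight $k$ with
\begin{equation}\label{thin}
|f\cap T|\le2\eta|T|+\Delta\qquad\text{for all }T\in\Tc
\end{equation}
is at most $2^{\eps k+2\Delta/\eta+N^{1-\gamma_1}}$.
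\end{proposition}

\begin{proof}
Take $L=20$, take $\eta$ from \eqref{small}, and start with $\Tc=\{\emptyset\}$. Suppose that the bound fails for some $(k,\Delta)$, and let $f$ be uniform on the words being counted. Apply Proposition~\ref{master} and put $T=\{x:\alpha_x>3\eta\}$. For a small absolute $\gamma_1$,
\[
H(f)\le\E|T|+\eps k+N^{1-\gamma_1}.
\]
Thus $\E|T|\ge2\Delta/\eta$, and $\E[|f\cap T|-2\eta|T|]\ge\eta\E|T|\ge2\Delta$. So $|f\cap T|>2\eta|T|+\Delta$ with probability at least $1/N$.

Add the at most $2^{\beta N}$ possible values of $T$ to $\Tc$. This reduces the count for $(k,\Delta)$ by a factor of at least $1-1/N$, which can happen at most $N^2$ times for each pair. The process therefore stops with $\log|\Tc|\le\beta N+O(m)\le N^{1-\gamma_1}$.
\end{proof}

\subsection{From the entropy bound to the weight of competing codewords}

We consider both channels at capacity. Let $s$ now denote the syndrome map of $\Cc$.

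\begin{proposition}\label{gap}
Fix a sufficiently small $\eps>0$. Each of the following holds with probability $1-O(N^{-2})$.
\begin{enumerate}
\item[(E)] Let $S$ contain each point independently with probability $p=R+O(N^{-1/3})$, and put $w=\rho/2$. Every nonzero $f\in\Cc$ vanishing on $S$ satisfies $\big||f|/N-w\big|<2\eps$.
\item[(S)] Let $Z$ be i.i.d.\ $\mathrm{Ber}(p)$, where $p<1/2$ and $h(p)=\rho+O(N^{-1/3})$, and put $w=2p(1-p)$. Let $Z'$ be a conditionally independent copy of $Z$ given $s(Z)$. Then $f=Z+Z'$ is zero or satisfies $\big||f|/N-w\big|<2\eps$.
\end{enumerate}
\end{proposition}

\begin{proof}
In (E), a given word $f$ vanishes on $S$ with probability $(1-p)^{|f|}$. In (S), writing $\pi$ for the law of $Z$, a given $f\in\Cc\setminus\{0\}$ occurs with probability
\[
\sum_z\frac{\pi(z)\pi(z+f)}{\pi(z+\Cc)}\le\sum_z\sqrt{\pi(z)\pi(z+f)}=\big(2\sqrt{p(1-p)}\big)^{|f|}.
\]
So Lemma~\ref{light} disposes of all weights below $k_0$.

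In both cases $h(w)\ge\rho+c$, so Proposition~\ref{strict} applies for small $\eps$. Suppose that some weight $k\ge k_0$ with $|k/N-w|\ge2\eps$ occurs with probability at least $N^{-3}$. Condition on this event and, in case (E), choose one such word $f$. Take $B$ and $\alpha$ from Proposition~\ref{strict}.

Let $\omega$ be the indicator of $S$ in case (E), and $\omega=Z$ in case (S). Its law now has divergence at most $3m$ from the i.i.d.\ law. Put $p_x=\pp[\omega_x=1\mid f_B]$. Divergence from a product measure is superadditive, so
\begin{equation}\label{super}
\sum_xI(\omega_x;f_x\mid f_B)\le H(f)+3m,\qquad \E\sum_x(p_x-p)^2\le|B|+3m.
\end{equation}
In case (S) the second bound also holds for $p'_x=\pp[Z'_x=1\mid f_B]$. In case (E) put $p'_x=p$.

Fix $x$ and the value of $f_B$. Let $J$ be the mutual information of $\omega_x$ and $f_x$ given this value, and put $\delta_x=|p_x-p|+|p'_x-p|+N^{-1/3}$. We claim that
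\begin{equation}\label{single}
J\ge\max\big\{h(\alpha_x)-\rho+(\alpha_x-w)^2,\ t_0^2\alpha_x\big\}-O(\delta_x),
\end{equation}
where $t_0=p$ in case (E) and $t_0=\frac12-p$ in case (S). The first bound follows from Pinsker's inequality and the identities
\begin{align*}
\text{(E)}\quad J&=h(\alpha_x)-(1-p_x)+(1-p_x)\Big(1-h\Big(\frac{\alpha_x}{1-p_x}\Big)\Big),\\
\text{(S)}\quad J&=h(\alpha_x)-h(p'_x)+I(Z_x;Z'_x).
\end{align*}
In (S) we use that independent bits with means $p_x,p'_x$ differ with probability $w+O(\delta_x)$.

For the second bound, put $t=|\pp[\omega_x=1\mid f_x=1]-p_x|$. Pinsker's inequality gives $J\ge\alpha_xt^2\ge2t_0\alpha_xt-t_0^2\alpha_x$. The probability that $\omega_x=f_x=1$ is $0$ in case (E) and $(\alpha_x+p_x-p'_x)/2$ in case (S). In both cases $\alpha_xt\ge\alpha_xt_0-O(\delta_x)$, which proves \eqref{single}.

If $\eps\le t_0$, the maximum in \eqref{single} is at least $\Phi(\alpha_x)$. By \eqref{super} and Cauchy--Schwarz,
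\[
H(f)\ge\E\sum_x\Phi(\alpha_x)-O\big(N2^{-m^{0.9}/2}\big).
\]
This contradicts Proposition~\ref{strict}. A union bound over $k$ finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{main} (1)}

\subsubsection{Stability of predictability}

Let $\ell(p)=\frac12-\sqrt{p(1-p)}$. This function is convex and satisfies $|\ell(p)-\ell(p')|\le\sqrt{|p-p'|}$. Let $Y\in\F_2^S$ have density $P$ with respect to the uniform measure. We measure the predictability of a coordinate by
\[
\lambda_x(Y)=\E\,\ell\big(\pp[Y_x=1\mid Y_{S\setminus x}]\big)=\tfrac12\Big(1-\E_y\sqrt{P(y)P(y+e_x)}\Big),
\]
where $y$ is uniform. The next lemma says that, after a few coordinates are deleted, a small perturbation cannot destroy predictability.

\begin{lemma}\label{stable}
Let $Y$ be any random vector of $N$ bits and let $0<\tau<1/4$. There is a set $S$ of all but $C\sqrt\tau N$ coordinates such that every random $Y'\in\F_2^S$ satisfies
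\[
\sum_{x\in S}\big(\lambda_x(Y_S)-\lambda_x(Y')\big)_+\le CN\Big(\sqrt\tau+\tau^{-1}\sqrt{W_1(Y_S,Y')/N}\Big)^{1/4}.
\]
\end{lemma}

\begin{proof}
Given $S$, let $S_t$ be obtained by deleting each point independently with probability $t$. Put
\[
g_Y(t)=-\frac{d}{dt}\E H(Y_{S_t})=\sum_{x\in S}\E H(Y_x\mid Y_{S_t\setminus x}),
\]
which increases with $t$. Starting from the full set, delete points at rate $2\tau$ in $\lceil\tau^{-1/2}\rceil$ successive rounds. The sum over all $x$ of the entropy of $Y_x$ given the other surviving coordinates increases within $[0,N]$. In some round its expected increase is at most $\sqrt\tau N$. So some realization $S$ of the set surviving before that round misses at most $C\sqrt\tau N$ points and satisfies
\[
g_Y(2\tau)-g_Y(0)\le C\sqrt\tau N.
\]

Write $Y$ for $Y_S$, couple it optimally with $Y'$, and put $D=Y+Y'$. Then $H(D)\le2\sqrt{N\,W_1(Y,Y')}$. Define $g_{Y'}$ as above, and define $g_*$ with the entropies conditioned on $D$. The function $g_*$ is the same for $Y$ and $Y'$. Conditioning on $D$ changes an entropy by at most $H(D)$. Integrating over $[0,\tau]$ and over $[\tau,2\tau]$ therefore gives
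\[
g_*(\tau)\ge g_Y(0)-H(D)/\tau,\qquad g_{Y'}(\tau)\le g_Y(2\tau)+2H(D)/\tau.
\]
Consider the quantities
\[
i_x=\E I(Y'_x;D\mid Y'_{S_\tau\setminus x}),\qquad j_x=\E I(Y_x;Y_{S\setminus x}\mid Y_{S_\tau\setminus x}).
\]
Their sums over $x$ are $g_{Y'}(\tau)-g_*(\tau)$ and $g_Y(\tau)-g_Y(0)$. Both are at most $C\sqrt\tau N+3H(D)/\tau$.

Write $\ell[\,\cdot\mid\cdot\,]$ for the expected value of $\ell$ at the conditional mean. Extra conditioning increases it, by convexity. By Pinsker's inequality, the increase is at most the fourth root of the information gained. Hence
\begin{align*}
\lambda_x(Y')&\ge\ell[Y'_x\mid Y'_{S_\tau\setminus x}]\ge\ell[Y'_x\mid Y'_{S_\tau\setminus x},D]-i_x^{1/4}
=\ell[Y_x\mid Y_{S_\tau\setminus x},D]-i_x^{1/4}\\
&\ge\ell[Y_x\mid Y_{S_\tau\setminus x}]-i_x^{1/4}\ge\lambda_x(Y)-i_x^{1/4}-j_x^{1/4}.
\end{align*}
Summing over $x$ and using concavity proves the lemma.
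\end{proof}

\subsubsection{The output is nearly uniform just above capacity}

\begin{proposition}\label{unif}
Let $\delta<1/2$ satisfy $h(\delta)=\rho+N^{-1/3}$. Let $Y=X+Z$, with $X$ uniform in $\Cc$ and $Z$ i.i.d.\ $\mathrm{Ber}(\delta)$. Then $N-H(Y)\le N^{1-\gamma_2}$.
\end{proposition}

\begin{proof}
\emph{Step 1: single coordinates are unpredictable.} Let $Z'$ and $\pi$ be as in Proposition~\ref{gap}(S) and its proof. With probability $1-o(1)$,
\[
\pi(Z)\le2^{-\rho N-N^{2/3}/2}\qquad\text{and}\qquad\pi(Z+\Cc)\ge2^{-\rho N}/N.
\]
Thus $\pp[Z'=Z]=o(1)$, and Proposition~\ref{gap} gives $\E|Z+Z'|/N=2\delta(1-\delta)+o(1)$.

Put $p_x=\pp[Z_x=1\mid Y]=\pp[Z_x=1\mid s(Z)]$. By transitivity, $\E|Z+Z'|/N=2\delta(1-\delta)-2\Var(p_x)$, so $\Var(p_x)=o(1)$. Let $M_x$ be the conditional mean of $(-1)^{X_x}$ given the other coordinates of $Y$. Bayes' rule gives $|p_x-\delta|\ge\delta|M_x|$. Hence $\lambda_x(Y)\le\E M_x^2=o(1)$ for all $x$.

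\emph{Step 2: a random dual codeword.} Put $\theta=1-2\delta$ and fix $\eps>0$ with $2^\eps\theta\le1$. Take $\eta$ and $\Tc$ from Proposition~\ref{cont} applied to $\Cc^\perp$. Take $S$ from Lemma~\ref{stable} with $\tau=N^{-\gamma_1/24}$.

Let $P$ be the density of $Y_S$ and expand $\Psi=\sqrt P=\sum_u\widehat\Psi(u)\chi_u$ in characters. Call a function on $\F_2^S$ \emph{invariant} if it is unchanged by adding $f_S$ for every $f\in\Cc$. An invariant function takes the same value at $Y_S$ and at $Z_S$. Since $\Psi$ is invariant, $\widehat\Psi^2$ is a probability distribution on the words of $\Cc^\perp$ supported in $S$. Let $u$ have this distribution. By Parseval's identity and convexity,
\begin{equation}\label{marg}
\pp[u_x=1]=\lambda_x(Y_S)\le\lambda_x(Y)\le\eta\qquad(x\in S).
\end{equation}

\emph{Step 3: pinning hardly changes the marginals of $u$.} Let $B\subseteq S$. For each possible value $b$ of $u_B$, put
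\[
\Psi_b=\sum_{v:\,v_B=b}\widehat\Psi(v)\chi_v,
\]
and let $Y^b$ have the invariant density $\Psi_b^2/\|\Psi_b\|_2^2$. Then
\begin{equation}\label{margb}
\pp[u_x=1\mid u_B=b]=\frac12\Big(1-\frac{\E_y\Psi_b(y)\Psi_b(y+e_x)}{\|\Psi_b\|_2^2}\Big)\ge\lambda_x(Y^b).
\end{equation}

By Kantorovich duality, $W_1(Y_S,Y^b)=\E F_b(Y^b)$ for some $1$-Lipschitz $F_b$ with $\E F_b(Y_S)=0$. Averaging over $\Cc$, we may take $F_b$ invariant. Put $F=\max_bF_b$. The coordinates of $Z_S$ are independent, so the sub-Gaussian maximal inequality gives $\E F(Y_S)=\E F(Z_S)\le\sqrt{N|B|}$.

By Parseval's identity in the variables $y_B$, the function $\sum_b\Psi_b^2$ is the average of $P$ over these variables. So for $b$ distributed as $u_B$, the mixture of the $Y^b$ is $Y_S$ with its coordinates in $B$ replaced by uniform bits. Therefore
\[
\E_bW_1(Y_S,Y^b)\le\E F(Y_S)+|B|\le2\sqrt{N|B|}.
\]
The difference $\pp[u_x=1\mid u_B]-\pp[u_x=1]$ has mean zero, so its positive and negative parts have equal means. Lemma~\ref{stable}, \eqref{marg}, \eqref{margb} and Jensen's inequality now give
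\begin{equation}\label{pure}
\E\sum_x\big(\pp[u_x=1\mid u_B]-\eta\big)_+\le CN\big(\sqrt\tau+\tau^{-1}(|B|/N)^{1/4}\big)^{1/4}.
\end{equation}

\emph{Step 4: $u$ is sparse on every container.} Put
\[
\Gamma(u)=\max_{T\in\Tc}\big(|u\cap T|-\eta|T|\big)\ge0.
\]
Let $B$ contain each point of $S$ independently with probability $\tau^6$. Let $T^*\in\Tc$ maximize $\tau^{-6}|u\cap T\cap B|-\eta|T|$. The set $T^*$ depends only on $B$ and $u_B$, so \eqref{pure} gives
\[
\E\big[|u\cap T^*|-\eta|T^*|\big]\le CN\tau^{1/8}.
\]
For fixed $u$, the sub-Gaussian maximal inequality gives
\[
\E_B\max_{T\in\Tc}\big|\tau^{-6}|u\cap T\cap B|-|u\cap T|\big|\le C\tau^{-6}N^{1-\gamma_1/2}=CN\tau^6.
\]
Hence $\E\Gamma(u)\le CN\tau^{1/8}$. For some positive integer $\Delta\le CN\tau^{1/8}$, the set $\Uc=\{v\in\Cc^\perp:v\subseteq S,\ \Gamma(v)\le\Delta\}$ contains $u$ with probability at least $0.99$.

\emph{Step 5: the density is small.} Put $\Psi_1=\sum_{v\in\Uc}\widehat\Psi(v)\chi_v$. The sum of two words of $\Uc$ satisfies \eqref{thin} with $2\Delta$ in place of $\Delta$. Proposition~\ref{cont} and $2^\eps\theta\le1$ give
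\[
\E\Psi_1(Z_S)^2=\sum_{v,v'\in\Uc}\widehat\Psi(v)\widehat\Psi(v')\theta^{|v+v'|}\le\max_{v\in\Uc}\sum_{v'\in\Uc}\theta^{|v+v'|}\le\Lambda,
\]
where $\Lambda=(N+1)2^{4\Delta/\eta+N^{1-\gamma_1}}$. On the other hand, $Y_S$ has density $\Psi^2$, so by invariance
\[
\pp\big[|\Psi-\Psi_1|(Z_S)>\tfrac12\Psi(Z_S)\big]\le4\|\Psi-\Psi_1\|_2^2\le0.04.
\]
Thus $P(Z_S)\le4\Psi_1(Z_S)^2\le16\Lambda$ with probability at least $1/2$.

Changing one bit changes $\log P$ by at most $\log\frac{1-\delta}\delta$. So the mean of $\log P(Z_S)$ is within $O(\sqrt N)$ of its median. This mean is $|S|-H(Y_S)$, and we conclude that
\[
N-H(Y)\le N-|S|+\log\Lambda+O(\sqrt N)\le CN^{1-\gamma_1/192}.\qedhere
\]
\end{proof}

\subsubsection{All rates and all channels}

On BSC$(\delta)$ we have
\[
H(X\mid Y)=N(h(\delta)-\rho)+(N-H(Y)).
\]
As $\delta$ grows in $[0,1/2]$, $H(X\mid Y)$ increases and $N-H(Y)$ decreases. So Proposition~\ref{unif} gives, for every $\delta$,
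\begin{equation}\label{ent}
H(X\mid Y)\le(K-N\sC)_++N^{1-\gamma_3},
\end{equation}
where we may assume $\gamma_3\le1/10$. So far $\kappa\le R\le1-\kappa$. Both $H(X\mid Y)$ and $I(X;Y)$ increase with $r$, and consecutive rates differ by $O(m^{-1/2})$. Hence if $2\kappa\le\sC\le1-2\kappa$, then \eqref{ent} extends to all $r$.

By (T5) and Jensen's inequality, for every law of the input bit, a BMS channel carries at least as much information as the BSC of the same capacity. Apply this to one coordinate at a time, conditionally on the other outputs. It shows that $H(X\mid Y)$ is largest for the BSC. So \eqref{ent} holds uniformly over all $r$ and all BMS channels with $2\kappa\le\sC\le1-2\kappa$. This proves part (1). \qed

\subsection{Proof of Theorem \ref{main} (2): From entropy to block error}\label{sec:block}

Choose $\kappa$ with $3\kappa\le\sC\le1-3\kappa$. Put $\tau=N^{-\gamma_3/2}$ and $\gamma=\gamma_3/3$. The decoder works as follows.
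\begin{enumerate}
\item[(i)] Choose a set $F$ containing each point independently with probability $\tau$. Form $Y'$ from $Y$ by replacing each output in $F$ with the channel output of a fresh uniform bit.
\item[(ii)] List the codewords whose posterior probability given $Y'$ alone is at least $2^{-2N^{1-\gamma_3}}$.
\item[(iii)] Let $X'$ be the most likely word of the list given $Y_F$.
\item[(iv)] Output the most likely codeword, given $Y$, within distance $k_0/2$ of $X'$.
\end{enumerate}

The channel from $X$ to $Y'$ is BMS, with capacity at least $\sC-\tau-h(\tau)\ge R$. By \eqref{ent}, the variable $-\log\pp[X\mid Y']$ has mean at most $N^{1-\gamma_3}$. By symmetry this also holds for each fixed $X$. The log-likelihood ratios of this channel are bounded by $\log(2/\tau)\le m$. By bounded differences, the list misses $X$ with probability at most $\exp(-cN^{1-2\gamma_3}/m^2)$.

Condition on $X$ and $Y'$, which fixes the list. Points then belong to $F$ independently, each with probability at least $\tau/2$, and $Y_F$ is a fresh channel output. A word $X+f$ is at least as likely as $X$ given $Y_F$ with probability at most
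\[
\E\,\sB^{|f\cap F|}\le\exp\big(-\tau(1-\sB)|f|/2\big).
\]
The list has at most $2^{2N^{1-\gamma_3}}$ words, while $\tau k_0=N^{1-\gamma_3/2-o(1)}$. So $|X+X'|\le k_0/2$, except with total probability at most $2^{-N^{2/3}}$.

In that case step (iv) fails only if some $X+f$ with $0<|f|\le k_0$ is at least as likely as $X$ given $Y$. By Lemma~\ref{light}, this has probability at most
\[
\sum_{d\le k\le k_0}2^{o(k)}\sB^k\le2^{o(d)}\sB^d.
\]
This proves the upper bound.

If $R$ is bounded away from $0$, then $d=N^{1/2+o(1)}$ and the term $2^{-N^{2/3}}$ is negligible. For the lower bound, take a word $f$ of weight $d$ with $f_x=1$, and give the decoder the unordered pair $\{X,X+f\}$. Estimating $X_x$ is then decoding a repetition code of length $d$. By Chernoff's theorem, the error probability is $\sB^{(1+o(1))d}$. Since $P_{\rm bit}\le P_{\rm block}$, part (2) follows. \qed

\subsection{Proof of Theorem \ref{main} (3): From weights to the rank of a random set}

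Order $\F_2^m$ at random, and let $S_j$ consist of the first $K+j$ points. Let $\mu_j$ be the dimension of the subcode of $\Cc$ vanishing on $S_j$. The subcode of $\Cc^\perp$ supported in $S_j$ then has dimension $\mu_j+j$.

Fix $j$. Apply Proposition~\ref{gap}(E) to $\Cc$ and $S_j$, and to $\Cc^\perp$ and the complement of $S_j$. Conditioning on the size of the set costs a factor of at most $N+1$. So with probability $1-o(1)$, all nonzero words of the first subcode have weight $(\frac12+o(1))(N-|S_j|)$, and all nonzero words of the second have weight $(\frac12+o(1))|S_j|$.

The support of a linear code has size twice its average weight. Moreover, $\mu_{j+1}=\mu_j$ holds exactly when the new point lies outside the support of the first subcode for $S_j$. Equivalently, it lies in the support of the second subcode for $S_{j+1}$. Hence, with probability $1-o(1)$,
\begin{align*}
\pp[\mu_{j+1}=\mu_j\mid S_j]&=2^{-\mu_j}+o(1),\\
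\pp[\mu_{j+1}=\mu_j\mid S_{j+1}]&=1-2^{-(\mu_{j+1}+j+1)}+o(1).
\end{align*}
Put $q_j=\pp[\mu_j=0]$. Computing the probabilities of the events $\mu_j=\mu_{j+1}=0$ and $\mu_j=\mu_{j+1}\ge1$ in both ways gives
\[
q_j=(1-2^{-j-1})\,q_{j+1}+o(1),\qquad \tfrac34(1-q_{j+1})\le\tfrac12(1-q_j)+o(1).
\]
The inequality shows that $\limsup_m(1-q_J)\le(2/3)^J$ for each fixed $J$. Iterating the identity from $j$ to $J$ and letting $J\to\infty$ gives $q_j\to\prod_{i>j}(1-2^{-i})$. \qed

\begin{proof}[Proof of Corollary~\ref{ww}]
Take $r=(m-1)/2$, so that $K=N/2$. Let $S$ be a uniform subset of $\{0,1\}^m$, and consider the matrix of values on $S$ of the monomials of degree at most $r$. By the Whitney--Zaslavsky formula, the fraction in question equals $\E(-1)^{|S|-\rk_{\mathbb R}(S)}$, where $\rk_{\mathbb R}(S)$ is the real rank of this matrix \cite[Section 2]{An}.

The real rank is at least the rank over $\F_2$. By part (3) for $\Cc$ and $\Cc^\perp$, both ranks equal $\min(|S|,K)$ with probability $1-o(1)$. The fraction is therefore $\E(-1)^{(|S|-K)_+}+o(1)=\frac12+o(1)$.
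\end{proof}

\section{The optimal gap on the binary symmetric channel}\label{sec:open}

Theorem~\ref{main} gives the optimal error exponent on every BMS channel, but the optimal gap only for erasures. We expect the latter to hold for errors too.

\begin{conjecture}
Let $R$ be bounded away from $0$ and $1$, and let $\delta=\delta_m<1/2$ satisfy $\sqrt N\,(1-h(\delta)-R)\to\infty$. Then $P_{\rm block}\to0$ for $RM(m,r)$ on $\mathrm{BSC}(\delta)$.
\end{conjecture}

We have not been able to prove this. Proposition~\ref{gap}(S) holds throughout the critical window, so the loss occurs on the dual side. To identify a container in the proof of Proposition~\ref{unif} we reveal $N^{1-\Omega(1)}$ coordinates of $u$, and Lemma~\ref{stable} must delete more coordinates than that. The missing step is to show that $u$ is sparse on every container without these deletions.

\end{document}
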